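\documentclass[letterpaper]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\hop}{\mathsf{b}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\dr}{\mathrm{dr}}
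\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\re}{Re}

\title[Liquid Pure States of Ferroelectric Six-Vertex Models]{Existence and Fluctuations for Liquid Pure States of Ferroelectric Six-Vertex Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we construct the liquid pure states of a general ferroelectric six-vertex model. Aggarwal showed that this model has no pure state with slope in an explicit lens-shaped region $\mathfrak{H} \subset [0,1]^2$, and exactly one for each slope on $\partial \mathfrak{H}$. First, we prove that every remaining slope admits a pure state, so that the set of slopes of pure states is exactly $[0,1]^2 \setminus \mathfrak{H}$. Second, for slopes in $(0,1)^2 \setminus \overline{\mathfrak{H}}$, we show that the height variance of our state is at most logarithmic in every direction, and at least logarithmic along rows, columns, and all down-right directions. These states were predicted by Bukman--Shore in 1995.
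\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Preface}

Two basic questions about a random surface model are which slopes are attained by its pure states (translation-invariant, ergodic Gibbs measures), and how rough the surface is under each of them. For dimer models, the answers are due to Sheffield \cite{She} and Kenyon--Okounkov--Sheffield \cite{KOS}. Every slope in the interior of the allowed range is attained, and all but finitely many of these states are \emph{liquid}, meaning that the height variance grows logarithmically with distance.

Here we consider these questions for the six-vertex model with positive weights $(a_1, a_2, b_1, b_2, c_1, c_2)$ in its \emph{ferroelectric phase}, where
\[
\Delta = \frac{a_1 a_2 + b_1 b_2 - c_1 c_2}{2 \sqrt{a_1 a_2 b_1 b_2}} > 1.
\]
The slope of a state is the pair $(s,t) \in [0,1]^2$ of densities of occupied vertical and horizontal edges. Bukman--Shore \cite{BS} predicted a phase diagram organized around an open region $\mathfrak{H}$ bounded by two hyperbolas, given in \eqref{lens} below. In the formulation of \cite{Agg22}, it has three parts in addition to the frozen states on the boundary of the square.

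\begin{enumerate}
\item Slopes in $\mathfrak{H}$ carry no pure state.
\item Slopes on $\partial \mathfrak{H}$ carry pure states with Kardar--Parisi--Zhang fluctuations.
\item Slopes in $(0,1)^2 \setminus \overline{\mathfrak{H}}$ carry liquid pure states.
\end{enumerate}

The first two parts are theorems of Aggarwal, who constructed and analyzed the states on $\partial \mathfrak{H}$ in \cite{Agg18}, and proved their uniqueness, together with the nonexistence statement, in \cite{Agg22}. The third part was left open there, including the existence of the states. To our knowledge, no pure state with a slope in that region has been constructed since.

The usual route to existence is through strict convexity of the surface tension. Lammers--Tassy \cite{LT} proved this by stochastic monotonicity when $c_1 c_2 \ge \max \{ a_1 a_2, b_1 b_2 \}$, a condition that fails when $\Delta > 1$. Another route is the Bethe ansatz in external fields, whose roots are complex. It was carried out for the five-vertex model by de Gier--Kenyon--Watson \cite{GKW}, and recently for square ice, in a range of fields, by Bufetov--Obukhov \cite{BO}. Logarithmic variance was proved by Duminil-Copin--Karrila--Manolescu--Oulamara \cite{DKMO} for symmetric weights with $-1 \le \Delta \le \frac{1}{2}$, and Gaussian free field limits were obtained in \cite{DKLM, OAI}. These three works concern the balanced slope $(\frac12, \frac12)$ and $\Delta < 1$.

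We have two results. First, every slope outside $\mathfrak{H}$ is the slope of a pure state, for all ferroelectric weights. Second, for each slope in the third region, we construct a pure state with logarithmic height fluctuations, in the sense of Theorem \ref{main}.

The proof does not diagonalize the six-vertex transfer matrix. We work instead with \emph{$q$-bosons} on a large ring. Their transfer matrices are normal and have a complete basis of Bethe vectors with \emph{real} roots. We stack these matrices in the ground state and record which rows carry a particle across one fixed bond, which we call the \emph{seam}. The Yang--Baxter equation then produces a six-vertex Gibbs measure whose law along any down-right path is that of the seam. This use of the Yang--Baxter equation is due to Borodin--Bufetov--Wheeler \cite{BBW}, who started from the empty state on a half-line and obtained the stochastic six-vertex model in a quadrant; He--Wheeler \cite{HW} gave a periodic variant. Starting from a ground state of positive density supplies an additional parameter, and varying it sweeps out the liquid region.

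To estimate fluctuations, we express the height variance as a spectral integral. The Bethe ansatz shows that the relevant excitations of momentum $k$ have energy at least $c|k|$. Commutator identities control the first and third energy moments, in the spirit of Feynman's argument for liquid helium \cite{Fey}. Together these give the two logarithmic bounds. We prove them for approximate ground states as well, which lets us pass to the ergodic components of our measure.

Throughout, $c$ and $C$ denote positive constants that may change between appearances, and $\one_A$ denotes the indicator of $A$.

\subsection{Gibbs Measures and Height Functions}

A \emph{six-vertex ensemble} assigns $0$ (vacant) or $1$ (occupied) to each edge of $\Z^2$, subject to the following rule. If $(i_1, j_1; i_2, j_2)$ are the values on the south, west, north, and east edges at a vertex, then $i_1 + j_1 = i_2 + j_2$. The vertex weights are
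\begin{align*}
\wt(0,0;0,0) &= a_1; & \wt(1,0;1,0) &= b_1; & \wt(1,0;0,1) &= c_1; \\
\wt(1,1;1,1) &= a_2; & \wt(0,1;0,1) &= b_2; & \wt(0,1;1,0) &= c_2.
\end{align*}
The weight $\wt(\mathcal{E})$ of an ensemble $\mathcal{E}$ on a finite domain is the product of its vertex weights. A probability measure on ensembles is \emph{Gibbs} if, given the arrow configurations outside any finite domain, the conditional law inside is proportional to $\wt$. A \emph{pure state} is a Gibbs measure that is invariant and ergodic under translations by $\Z^2$. Its \emph{slope} $(s,t)$ consists of the probabilities that a given vertical edge and a given horizontal edge are occupied.

We label each face by its southwest corner. The \emph{height function} $h$ on faces is defined by setting $h(0,0) = 0$ and adding the value of the edge crossed at each step to the west or north. The vertex rule makes this consistent, and $\E [h(x,y)] = ty - sx$ under a translation-invariant measure of slope $(s,t)$.

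\subsection{Results}

As in \cite{Agg22}, we assume that $\Delta > 1$ and $a_1 a_2 > b_1 b_2$. The other ferroelectric case follows by complementing the vertical edges and reflecting in the $x$-axis, which reverses the sign condition on $xy$ below. Define $0 < B_1 < B_2 < 1$ and $\kappa > 1$ by
\[
B_1 = \big( \Delta - \sqrt{\Delta^2 - 1} \big) \sqrt{\frac{b_1 b_2}{a_1 a_2}}; \qquad B_2 = \big( \Delta + \sqrt{\Delta^2 - 1} \big) \sqrt{\frac{b_1 b_2}{a_1 a_2}}; \qquad \kappa = \frac{1 - B_1}{1 - B_2},
\]
and set
\begin{equation}
\label{lens}
\varphi(s) = \frac{\kappa s}{(\kappa - 1) s + 1}; \qquad \mathfrak{H} = \big\{ (s,t) \in (0,1)^2 : t < \varphi(s), \ s < \varphi(t) \big\}.
\end{equation}
This is the region of \cite{Agg22}, by Remark 3.3 there. The following theorem will be established in Section \ref{Reduction}.

\begin{thm}
\label{main}
Fix positive weights with $\Delta > 1$ and $a_1 a_2 > b_1 b_2$, and let $(s,t) \in (0,1)^2 \setminus \overline{\mathfrak{H}}$. There exist a pure state $\mu_{s,t}$ of slope $(s,t)$ and constants $c, C > 0$ such that the following holds for every $z = (x,y) \in \Z^2$ with $|z| \ge C$.
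\begin{enumerate}
\item We have $\Var_{\mu_{s,t}} h(z) \le C \log |z|$.
\item If $xy \le 0$, then $\Var_{\mu_{s,t}} h(z) \ge c \log |z|$.
\end{enumerate}
\end{thm}

Combined with \cite{Agg22}, this settles the existence question for all slopes.

\begin{cor}
\label{slopes}
For these weights, a pure state of slope $(s,t) \in [0,1]^2$ exists if and only if $(s,t) \notin \mathfrak{H}$.
\end{cor}

\begin{proof}
By \cite[Theorem 1.2]{Agg22}, there is no pure state with slope in $\mathfrak{H}$, and there is one for each slope in $\partial \mathfrak{H}$. By Theorem \ref{main}, only the boundary of the square remains. If $t \in \{0,1\}$, give every horizontal edge the value $t$, and occupy entire vertical lines independently with probability $s$. This measure is ergodic. It is Gibbs because its boundary values on any rectangle admit only one filling. The case $s \in \{0,1\}$ is symmetric.
\end{proof}

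The lower bound also extends to all but a sparse set of the remaining points.

\begin{cor}
For any $\delta > 0$ there is $c_\delta > 0$ such that $\Var_{\mu_{s,t}} h(z) \ge c_\delta \log N$ for all but $O(N^{1+\delta})$ points $z \in [-N,N]^2$.
\end{cor}

\begin{proof}
Take $c_\delta = c \delta / 4$. If two points $z, z'$ in one row both violate the bound, then $\Var h(z - z') < c \delta \log N$, by translation invariance and the triangle inequality. Theorem \ref{main} then gives $|z - z'| \le \max \{ C, N^\delta \}$.
\end{proof}

\begin{rem}
We do not prove that $\mu_{s,t}$ is the only pure state of its slope, as is conjectured \cite{Agg22}. Nor do we obtain the lower bound at every point with $xy > 0$.
\end{rem}

The rest of the paper proceeds as follows. Section \ref{Preliminaries} introduces the $q$-boson ring and its seam. Section \ref{Construction} constructs the Gibbs measures and proves Theorem \ref{main}, assuming three propositions about the ring. Two of these are established in Section \ref{Spectrum} and the third in Section \ref{Fluctuations}.

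\section{Preliminaries on the $q$-Boson Ring}
\label{Preliminaries}

In this section we recall the diagonalization of the $q$-boson transfer matrices, set notation for the limit of large rings, and define the seam. Throughout, $q = B_1 / B_2 \in (0,1)$.

\subsection{Transfer Matrices and Bethe Vectors}

On $\ell^2(\Z_{\ge 0})$, let $\sN |j\rangle = j |j \rangle$ and $\beta |j\rangle = \sqrt{1 - q^j} \, |j-1\rangle$. Then $\beta^* \beta = 1 - q^{\sN}$ and $\beta \beta^* = 1 - q^{\sN + 1}$. Define
\[
\sL_{00}(u) = 1; \qquad \sL_{01}(u) = u \beta; \qquad \sL_{10}(u) = \beta^*; \qquad \sL_{11}(u) = u.
\]
Place a copy of this space at each site $x \in \Z / L\Z$, where $L$ is large. Basis vectors are configurations $\lambda = (\lambda_x)$ of occupation numbers. \emph{Bond} $x$ joins the sites $x$ and $x+1$. The transfer matrix is
\[
\sT(u) = \sum_{\eta \in \{0,1\}^{\Z/L\Z}} \prod_x \sL^{(x)}_{\eta(x-1), \eta(x)}(u).
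\]
It preserves the number of particles and has nonnegative entries for $u > 0$. Replacing $\eta$ by $1 - \eta$ shows that $\sT(u)^* = u^L \sT(u^{-1})$ for such $u$. The coefficient of $u$ in $\sT(u)$ is $\sT_1 = \sum_x \hop_x$, where $\hop_x = \beta_x \beta_{x+1}^*$. Let $\sU$ denote the shift moving every particle one site to the right.

Define
\[
P(\theta) = \frac{1 - q^2}{|1 - q e^{i\theta}|^2}; \qquad \phi(\theta) = \int_0^\theta P, \qquad \text{so that} \quad e^{i \phi(\theta)} = \frac{e^{i\theta} - q}{1 - q e^{i \theta}}.
\]
Given $-\pi \le \theta_1 < \cdots < \theta_n < \pi$, set $p(\theta) = \theta + L^{-1} \sum_j \phi(\theta - \theta_j)$. Call $\vartheta$ a \emph{slot} if its \emph{label} $\frac{L}{2\pi} p(\vartheta)$ belongs to $\Z + \frac{n+1}{2}$. There are $L + n$ slots modulo $2\pi$. We call $\{ \theta_j \}$ a \emph{Bethe set} if every $\theta_j$ is a slot. In that case $I_j$ denotes the label of $\theta_j$, and the other $L$ slots are called \emph{vacant}.

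The next lemma is essentially known; completeness is due to van Diejen \cite{vD}. We include its derivation from the algebraic Bethe ansatz in our conventions.

\begin{lem}
\label{bethe}
The $n$-particle space has an orthonormal basis of \emph{Bethe vectors} $\Phi$, indexed by the Bethe sets. On $\Phi$, the eigenvalues of $\sU$, $\sT_1$, and $\sT(u)$ are
\begin{equation}
\label{eigenvalues}
e^{i \sum_j \theta_j}; \qquad (1 - q) \sum_j e^{i \theta_j}; \qquad \Lambda_\Phi(u) = \prod_{\vartheta \text{ vacant}} (1 - u e^{i \vartheta}).
\end{equation}
The labels $(I_j)$ determine $\Phi$, and there is a Bethe vector $\Phi_0$ with $I_j = j - \frac{n+1}{2}$.
\end{lem}

\begin{proof}
Put $z_j = e^{i\theta_j}$ and $Q(u) = \prod_j (1 - u z_j)$, and define $\Lambda$ by
\begin{equation}
\label{tq}
\Lambda(u) Q(u) = Q(qu) + q^n u^L Q(q^{-1} u).
\end{equation}
At $u = e^{-i\vartheta}$, the ratio of the second term on the right to the first is $(-1)^n e^{-i L p(\vartheta)}$. The right side is thus the product of $1 - u e^{i\vartheta}$ over all slots. So for a Bethe set, $\Lambda$ is the polynomial in \eqref{eigenvalues}.

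Let $\mathsf{B}(u)$ be the $(1,0)$ entry of $\sL^{(1)}(u) \cdots \sL^{(L)}(u)$. The algebraic Bethe ansatz (see \cite{BIK} and \cite[Section 7.1]{Kor}) states that if the $z_j$ are distinct and $\Lambda$ has no poles, then $\Phi = \mathsf{B}(z_1^{-1}) \cdots \mathsf{B}(z_n^{-1}) |0\rangle$ satisfies $\sT(u) \Phi = \Lambda(u) \Phi$. The coefficient in $\Phi$ of the configuration with every particle at site $1$ is $\prod_{j \le n} (1 - q^j)^{1/2} \ne 0$. With every particle at site $2$, it is the same number times $\prod_j z_j^{-1}$. Comparing Taylor coefficients in \eqref{tq} recovers $Q$ from $\Lambda$, so distinct Bethe sets have distinct eigenvalues.

To count Bethe sets we follow Yang--Yang \cite{YY}. The equations $L \theta_j + \sum_k \phi(\theta_j - \theta_k) = 2\pi I_j$ are the critical point equations of a strictly convex, coercive function on $\mathbb{R}^n$, so they have a unique solution. It satisfies $\theta_1 < \cdots < \theta_n < \theta_1 + 2\pi$ exactly when the integers $d_j = I_j - j + \frac{n+1}{2}$ satisfy $d_1 \le \cdots \le d_n \le d_1 + L$. Passing to $(\theta_2, \ldots, \theta_n, \theta_1 + 2\pi)$ replaces $d$ by $(d_2, \ldots, d_n, d_1 + L)$. Bethe sets therefore correspond to multisets of size $n$ in $\Z / L\Z$, whose number is the dimension of the space. The solution with $d = 0$ is symmetric about $0$, so it lies in $(-\pi, \pi)$; this is $\Phi_0$.

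Thus the Bethe vectors form a basis and the $\sT(u)$ commute. They are then normal for $u > 0$, which gives orthogonality. The joint eigenspaces are one-dimensional, so $\Phi$ is an eigenvector of $\sU$, and the two coefficients above give its eigenvalue. That of $\sT_1$ is read from \eqref{tq}.
\end{proof}

\subsection{Dressed Functions}

Fix $\alpha \in (0,\pi)$, and let $A = [-\alpha, \alpha]$, viewed as an arc of $\mathbb{R} / 2\pi\Z$ with complement $A^c$. The following notions are standard for the Bose gas \cite{YY, KBI}. Write $\cP F(\theta) = \frac{1}{2\pi} \int_{-\pi}^{\pi} P(\theta - \theta') F(\theta') \, d\theta'$. The map $F \mapsto \cP(\one_A F)$ is a strict contraction in the supremum norm. So any bounded $F$ has a \emph{dressing} $F^{\dr}$, defined on the whole circle by
\[
F^{\dr} = F + \cP(\one_A F^{\dr}).
\]
Dressing preserves smoothness and parity. Set $Z = 1^{\dr} \ge 1$ and $\rho = \frac{1}{2\pi} \int_A Z$. The symmetry of $\cP$ and integration of the equation for $Z$ give
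\begin{equation}
\label{zidentities}
\int_A F^{\dr} = \int_A Z F; \qquad \int_{A^c} Z = 2\pi.
\end{equation}
On odd functions, $\cP$ acts on $[0,\pi]$ through the kernel $\frac{1}{2\pi} \big( P(\theta - \theta') - P(\theta + \theta') \big) \ge 0$. Hence
\begin{equation}
\label{odd}
F^{\dr} \ge F \text{ on } [0,\pi], \qquad \text{if $F$ is odd and nonnegative on $[0,\pi]$}.
\end{equation}

Choose $\zeta \in \mathbb{R}$ so that the even function $\varepsilon = \big( \zeta - 2(1-q) \cos \big)^{\dr}$ vanishes at $\pm \alpha$. Differentiating its equation produces no boundary terms, so $\varepsilon' = 2(1-q) \sin^{\dr}$, which is positive on $(0,\pi)$ by \eqref{odd}. Thus $\varepsilon$ is negative inside $A$ and positive outside, and $|\varepsilon(\theta)|$ is comparable to the distance from $\theta$ to $\{ \pm \alpha \}$. Integrating the equation for $\varepsilon$ gives the formula for $\zeta$ in
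\[
\zeta = \frac{1}{2\pi} \int_{A^c} \varepsilon > 0; \qquad e_0 = - \frac{1}{2\pi} \int_A \varepsilon > 0,
\]
and the second equation defines $e_0$. Finally, for $u > 0$ define the real-analytic functions
\begin{equation}
\label{tau}
\mathfrak{f}(u) = \frac{1}{2\pi} \int_{A^c} \log |1 - u e^{i\theta}| \, Z(\theta) \, d\theta; \qquad \tau_\alpha(u) = u \mathfrak{f}'(u) = \frac{1}{2\pi} \int_{A^c} \frac{u e^{i\theta}}{u e^{i\theta} - 1} Z(\theta) \, d\theta.
\end{equation}

\subsection{The Ground State and the Seam}
\label{Seam}

From now on we work with $n = \lfloor \rho L \rfloor$ particles, unless stated otherwise. Let $\Omega$ be the positive unit Perron--Frobenius eigenvector of the irreducible matrix $\sT_1 + \sT_1^*$. It is a Bethe vector, so $\sU \Omega = \Omega$ and $\sT_1 \Omega = \sT_1^* \Omega = E \Omega$ for some $E > 0$. Define the commuting self-adjoint operators
\[
\sH = 2E - \sT_1 - \sT_1^* \ge 0; \qquad \sJ = i (\sT_1^* - \sT_1),
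\]
both of which annihilate $\Omega$. We denote their eigenvalues on a Bethe vector by $\omega$ (its \emph{energy}) and $\mathfrak{j}$.

For a word $\bw = (w_1, \ldots, w_m)$ of positive numbers, set $\widehat{\sT}_{\bw} = \prod_i \sT(w_i) / \Lambda_\Omega(w_i)$, and write $\widehat{\Lambda}_{\bw}$ for its eigenvalue on a Bethe vector. This operator is normal, has nonnegative entries, and fixes $\Omega$. So it has norm one.

The \emph{stack} with word $\bw$ is the random sequence of configurations $\lambda^{(0)}, \ldots, \lambda^{(m)}$ and bond variables $\eta_1, \ldots, \eta_m \in \{0,1\}^{\Z/L\Z}$ with law
\[
\Omega(\lambda^{(0)}) \, \Omega(\lambda^{(m)}) \prod_{i=1}^m \frac{1}{\Lambda_\Omega(w_i)} \prod_x \big\langle \lambda_x^{(i)} \big| \sL_{\eta_i(x-1), \eta_i(x)}(w_i) \big| \lambda_x^{(i-1)} \big\rangle.
\]
This is a Markov chain in which each $\lambda^{(i)}$ has law $\Omega^2$. Deleting its first or last row gives the stack of the shortened word. Its \emph{seam} is the vector $(\eta_1(0), \ldots, \eta_m(0))$.

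Given $u > 0$, we always write $v = \kappa u$. We restrict $L$ to a subsequence along which the law of the seam converges for every word $\bw$ in the letters $\{u, v\}$, and we denote the limit by $D_{\bw}$. Below, $L$ is sufficiently large, and constants may depend on $q$, $\alpha$, $u$, $v$ but not on $L$ or $\bw$.

\section{Construction of the Pure States}
\label{Construction}

In Section \ref{Reduction} we state four propositions and deduce Theorem \ref{main} from them. The one that constructs the Gibbs measure is proved in Section \ref{YangBaxter}.

\subsection{Proof of Theorem \ref{main}}
\label{Reduction}

The first two propositions concern the ground state and will be established in Section \ref{Spectrum}.

\begin{prop}
\label{freeenergy}
For every $u > 0$, we have $L^{-1} \log \Lambda_\Omega(u) \to \mathfrak{f}(u)$ as $L \to \infty$.
\end{prop}

\begin{prop}
\label{crowded}
Fix $K \ge 1$. If $\lambda$ has law $\Omega^2$, then $\mathbb{P} [\max_x \lambda_x \ge K] \to 1$ as $L \to \infty$.
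\end{prop}

A \emph{staircase} is a path of faces taking steps to the west and north, that is, a down-right path traversed backwards. Its word has a letter $u$ for each step west and a letter $v$ for each step north. Its \emph{state} is the sequence of values of the edges that it crosses.

\begin{prop}
\label{gibbs}
For any $\alpha \in (0,\pi)$ and $u > 0$, there is a translation-invariant six-vertex Gibbs measure under which the state of every finite staircase with word $\bw$ has law $D_{\bw}$.
\end{prop}

For the last proposition, which will be established in Section \ref{Fluctuations}, let $\bw \in \{u,v\}^m$ and set $\tau_{\bw} = \sum_i \tau_\alpha(w_i)$. The laws $D_{\bw \bw \cdots \bw}$ define a stationary two-sided sequence of blocks in $\{0,1\}^m$. Let $F_i$ be the square of the difference between the sum of the $i$-th block and $\tau_{\bw}$. Let $\overline{F}$ be the almost sure limit of the ergodic averages of $(F_i)$.

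\begin{prop}
\label{fluctuations}
There are constants $c, C > 0$, independent of $\bw$ and $m$, such that $c \log m - C \le \overline{F} \le C \log m + C$ almost surely.
\end{prop}

We next check that the parameters $(\alpha, u)$ reach every slope above the lens.

\begin{lem}
\label{onto}
If $0 < s < 1$ and $\varphi(s) < t < 1$, then there are $\alpha \in (0,\pi)$ and $u > 0$ with $\tau_\alpha(u) = s$ and $\tau_\alpha(\kappa u) = t$.
\end{lem}

\begin{proof}
The polynomial $\Lambda_\Omega$ has nonnegative coefficients. By Proposition \ref{freeenergy}, $\mathfrak{f}$ is therefore convex in $\log u$, so $\tau_\alpha$ is nondecreasing. It is analytic and has limits $0$ and $1$ at $0$ and $\infty$, by \eqref{zidentities} and \eqref{tau}. Hence it is strictly increasing. It is also jointly continuous in $(\alpha, u)$, so the solution $u(\alpha)$ of $\tau_\alpha(u) = s$ is continuous in $\alpha$.

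As $\alpha \to \pi$, the probability measure $\frac{1}{2\pi} \one_{A^c} Z \, d\theta$ concentrates at $\pi$, and so $\tau_\alpha(u) \to \frac{u}{1+u}$. Thus $u(\alpha) \to \frac{s}{1-s}$ and $\tau_\alpha(\kappa u(\alpha)) \to \varphi(s)$. As $\alpha \to 0$, we have $Z \to 1$ uniformly, and so $\tau_\alpha(u) \to \one_{u > 1}$ for $u \ne 1$. Thus $u(\alpha) \to 1$ and $\tau_\alpha(\kappa u(\alpha)) \to 1$. The intermediate value theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Either $t > \varphi(s)$ or $s > \varphi(t)$. Reflection in the diagonal exchanges $s$ with $t$, $b_1$ with $b_2$, and $c_1$ with $c_2$. It preserves $B_1$, $B_2$, and the condition $xy \le 0$. So we may assume that $t > \varphi(s)$. Choose $(\alpha, u)$ by Lemma \ref{onto}, and let $\mu$ be the measure of Proposition \ref{gibbs}.

Almost every ergodic component $\nu$ of $\mu$ is a pure state \cite[Theorem 14.17]{Geo}. For $m = m_1 + m_2 \ge 1$ with $m_1, m_2 \ge 0$, consider the periodic staircase whose period has $m_1$ steps west and $m_2$ steps north. By Proposition \ref{fluctuations}, for almost every $\nu$, the bounds on $\overline{F}$ hold $\nu$-almost surely for all $(m_1, m_2)$. Fix such a $\nu$. Translation invariance gives $\E_\nu [F_0] = \E_\nu [\overline{F}]$, and therefore
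\[
c \log m - C \le \E_\nu \Big[ \big( h(-m_1, m_2) - m_1 s - m_2 t \big)^2 \Big] \le C \log m + C.
\]
If $\nu$ has slope $(s', t')$, then $\E_\nu [h(-m_1, m_2)] = m_1 s' + m_2 t'$. The upper bound forces $(s', t') = (s,t)$, so the middle term is $\Var_\nu h(-m_1, m_2)$. Since $\Var_\nu h(z) = \Var_\nu h(-z)$, both claims hold with $\mu_{s,t} = \nu$ when $xy \le 0$. The upper bound for general $z$ follows by splitting $h(z)$ into a horizontal and a vertical increment.
\end{proof}

\subsection{Proof of Proposition \ref{gibbs}}
\label{YangBaxter}

By \cite[Corollary 3.2]{Agg22}, our model has the same Gibbs measures as the one with the stochastic weights $(1, 1, B_1, B_2, 1 - B_1, 1 - B_2)$. We use the latter weights in this section.

For a word $\bw$ of length $m$, let $\bW^{\bw}$ be the operator-valued matrix with entries
\[
\bW^{\bw}(\mathbf{i}, \mathbf{j}) = \sL_{i_m j_m}(w_m) \cdots \sL_{i_1 j_1}(w_1), \qquad \mathbf{i}, \mathbf{j} \in \{0,1\}^m.
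\]
Let $\bR$ be the stochastic matrix with entries $\bR \big( (i_1, j_1), (j_2, i_2) \big) = \wt(i_1, j_1; i_2, j_2)$. The Yang--Baxter equation (compare \cite{BBW}) reads
\begin{equation}
\label{ybe}
\bW^{(u,v)} \bR = \bR \, \bW^{(v,u)}.
\end{equation}
To verify it, note that $\bR$ fixes the states $00$ and $11$. On the states $(10, 01)$, the blocks of $\bR$ and $\bW^{(u,v)}$ are
\[
\bR_1 = \begin{pmatrix} 1 - B_1 & B_1 \\ B_2 & 1 - B_2 \end{pmatrix} \qquad \text{and} \qquad \begin{pmatrix} u & v (1 - q^{\sN + 1}) \\ u (1 - q^{\sN}) & v \end{pmatrix}.
\]
There \eqref{ybe} follows from $B_1 = q B_2$ and $u(1 - B_1) = v(1 - B_2)$. The other blocks reduce to the stochasticity of $\bR_1$ and the identity $(u, v) \bR_1 = (v, u)$.

On a half-line, crossings can be absorbed at infinity. On the ring we absorb them at a heavily occupied site, which Proposition \ref{crowded} provides.

\begin{proof}[Proof of Proposition \ref{gibbs}]
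Fix an $M \times M$ square of vertices and put $m = 2M$. Consider the staircases $\gamma$ from the face at its southeast corner to the face at its northwest corner. Let $\gamma_-$ be the one crossing the south and west boundary edges, and let $\gamma_+$ be the one crossing the east and north boundary edges. If $\gamma'$ lies northeast of $\gamma$, let $\bR_{\gamma \gamma'}$ be the matrix of partition functions of the region between them, indexed by their states. This matrix is stochastic and preserves the number $|\mathbf{i}|$ of occupied edges. Writing $\bW^\gamma$ for the matrix of the word of $\gamma$, repeated use of \eqref{ybe} gives
\begin{equation}
\label{intertwine}
\bW^{\gamma} \bR_{\gamma \gamma'} = \bR_{\gamma \gamma'} \bW^{\gamma'}.
\end{equation}

Given configurations $\lambda, \lambda'$, set $\bW^\gamma_x = \langle \lambda_x' | \bW^\gamma | \lambda_x \rangle$. In the stack with the word $\bw$ of $\gamma$, the probability that $\lambda^{(0)} = \lambda$, that $\lambda^{(m)} = \lambda'$, and that the seam equals $\mathbf{i}$ is
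\[
\varpi(\lambda, \lambda') \, \big( \bW_1^\gamma \cdots \bW_L^\gamma \big) (\mathbf{i}, \mathbf{i}), \qquad \text{where} \quad \varpi(\lambda, \lambda') = \frac{\Omega(\lambda) \Omega(\lambda')}{\Lambda_\Omega(u)^M \Lambda_\Omega(v)^M}.
\]
Define $\bV_x^\gamma(\mathbf{i}, \mathbf{j}) = \one_{|\mathbf{i}| - |\mathbf{j}| = \lambda_x' - \lambda_x} \prod_k w_k^{j_k}$. If $\lambda_x \ge K > m$, then
\begin{equation}
\label{wv}
(1 - q^{K-m})^m \, \bV_x^\gamma \le \bW_x^\gamma \le \bV_x^\gamma \qquad \text{entrywise}.
\end{equation}
Letting $\lambda_x \to \infty$ with $\lambda_x' - \lambda_x$ fixed shows that $\bV_x$ also satisfies \eqref{intertwine}. Since $\bV_x^\gamma(\mathbf{i}, \mathbf{j})$ depends on $\mathbf{i}$ only through $|\mathbf{i}|$, it is unchanged by left multiplication by any of the matrices $\bR_{\gamma' \gamma''}$. Hence
\begin{equation}
\label{absorb}
\bR_{\gamma \gamma_+} \bV_x^{\gamma_-} \bR_{\gamma_- \gamma} = \bV_x^{\gamma_-} \bR_{\gamma_- \gamma} = \bR_{\gamma_- \gamma} \bV_x^\gamma = \bV_x^\gamma.
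\end{equation}

When $\max_y \lambda_y \ge K$, let $x = x(\lambda)$ be the first site in $\{1, \ldots, L\}$ with $\lambda_x \ge K$. Summing over these $\lambda$ and all $\lambda'$, define the nonnegative matrix
\[
\mathbf{M} = \sum_{\lambda, \lambda'} \varpi(\lambda, \lambda') \, \bW_1^{\gamma_+} \cdots \bW_{x-1}^{\gamma_+} \bV_x^{\gamma_-} \bW_{x+1}^{\gamma_-} \cdots \bW_L^{\gamma_-}.
\]
Give an ensemble $\mathcal{E}$ on the square the mass $\wt(\mathcal{E}) \mathbf{M}(\mathbf{j}, \mathbf{i})$, where $\mathbf{i}$ and $\mathbf{j}$ are its states on $\gamma_-$ and $\gamma_+$. By \eqref{intertwine} and \eqref{absorb}, the total mass of the ensembles with state $\mathbf{k}$ on $\gamma$ is
\[
\big( \bR_{\gamma \gamma_+} \mathbf{M} \bR_{\gamma_- \gamma} \big) (\mathbf{k}, \mathbf{k}) = \sum_{\lambda, \lambda'} \varpi(\lambda, \lambda') \big( \bW_1^\gamma \cdots \bW_{x-1}^\gamma \bV_x^\gamma \bW_{x+1}^\gamma \cdots \bW_L^\gamma \big) (\mathbf{k}, \mathbf{k}).
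\]
By \eqref{wv} and Proposition \ref{crowded}, this tends to $D_{\bw}(\mathbf{k})$ as $L \to \infty$ and then $K \to \infty$.

Taking subsequential limits, we obtain a probability measure $\mu_M$ on ensembles in the square. It equals $\wt(\mathcal{E})$ times a function of the boundary values, so it is Gibbs inside the square. Any staircase within the square extends to one between the two corners, so its state has the required law. Let $\mu$ be a subsequential limit, as $M \to \infty$, of the average of the $M^2$ translates of $\mu_M$ that cover the origin. It is translation-invariant. Both the Gibbs property and the staircase laws are conditions on finitely many edges at a time, so they pass to $\mu$.
\end{proof}

\section{Spectral Estimates}
\label{Spectrum}

In Section \ref{Counting} we derive a formula for the eigenvalues that is uniform over all Bethe vectors. We use it in Section \ref{Low} to describe the spectrum near the ground state and to prove Proposition \ref{freeenergy}, and in Section \ref{Crowded} to prove Proposition \ref{crowded}. Expansions of this kind are classical in the physics literature; see \cite{KBI}.

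\subsection{Particles and Holes}
\label{Counting}

Fix a Bethe vector $\Phi$, for the moment with any number $n \ge 0$ of particles. Call a root $\theta_j \notin A$ a \emph{particle}, and a vacant slot in $A$ a \emph{hole}. Let $y_\pm = \frac{L}{2\pi} p(\pm \alpha)$, and let $I_-$ and $I_+$ be the least and greatest labels of slots in $A$. The numbers
\[
\xi_+ = I_+ + \tfrac12 - y_+; \qquad \xi_- = y_- - I_- + \tfrac12
\]
lie in $[-\frac12, \frac12]$. For a function $f$ on the circle, set
\[
\Sigma(f) = \xi_+ f(\alpha) + \xi_- f(-\alpha) + \sum_{\text{particles}} f - \sum_{\text{holes}} f.
\]
Also set $G_u(\theta) = \log(1 - u e^{i\theta})$, using the principal branch, and $f_u = \big( \cP(\one_{A^c} G_u) \big)^{\dr} - G_u$. These functions are smooth away from $\theta = 0$, where they satisfy $f_u(-\theta) = \overline{f_u(\theta)}$.

\begin{lem}
\label{counting}
For any fixed smooth periodic $F$ and $u > 0$, uniformly in $n$ and $\Phi$,
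\begin{align}
\label{charge}
\sum_j F(\theta_j) &= \frac{L}{2\pi} \int_A F^{\dr} + \Sigma(F^{\dr}) + O(L^{-1}); \\
\label{loglambda}
\log \Lambda_\Phi(u) &= L \mathfrak{f}(u) + \Sigma(f_u) + O(L^{-1}) \pmod{2\pi i}.
\end{align}
If $u = 1$ and there is a hole at $0$, both sides of \eqref{loglambda} have real part $-\infty$.
\end{lem}

\begin{proof}
Put $f = F^{\dr}$. Since $\sum_j P(\theta - \theta_j) = L (p'(\theta) - 1)$, the dressing equation gives
\begin{equation}
\label{exact}
\sum_j F(\theta_j) = \frac{L}{2\pi} \int_A f + \sum_j f(\theta_j) - \frac{L}{2\pi} \int_A f p'.
\end{equation}
Let $\vartheta(y) = p^{-1}(2\pi y / L)$. We have $p' \ge 1$, and $|p''| \le C p'$ because $|P'| \le C P$. Thus $\vartheta' \le 2\pi / L$ and $|(f \circ \vartheta)''| \le C (\vartheta')^2 \le C \vartheta' / L$. The midpoint rule in the variable $y$ has error at most $\int |(f \circ \vartheta)''| = O(L^{-1})$, and so
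\begin{equation}
\label{midpoint}
\sum_{\text{slots in } A} f = \frac{L}{2\pi} \int_A f p' + \xi_+ f(\alpha) + \xi_- f(-\alpha) + O(L^{-1}).
\end{equation}
Adding the particles, removing the holes, and using \eqref{exact} proves \eqref{charge}.

By \eqref{eigenvalues}, $\log \Lambda_\Phi(u)$ is the sum of $G_u$ over the slots in $A^c$, minus its sum over particles, plus its sum over holes. The analogue of \eqref{midpoint} on $A^c$ gives
\[
\log \Lambda_\Phi(u) = \frac{L}{2\pi} \int_{A^c} G_u p' - \Sigma(G_u) + O(L^{-1}) = \frac{L}{2\pi} \int_{A^c} G_u + \sum_j F(\theta_j) - \Sigma(G_u) + O(L^{-1}),
\]
where now $F = \cP(\one_{A^c} G_u)$. Apply \eqref{charge}, and note from \eqref{zidentities} that $\int_A F^{\dr} = \int_{A^c} G_u (Z - 1)$. This yields \eqref{loglambda}.
\end{proof}

Let $\fe = \Sigma(\varepsilon)$, which is the sum of $|\varepsilon|$ over all particles and holes. By \eqref{charge}, the operator $\sG_L = \zeta \sum_x \sN_x - \sT_1 - \sT_1^*$ has eigenvalue
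\begin{equation}
\label{grand}
-L e_0 + \fe + O(L^{-1})
\end{equation}
on $\Phi$, for every $n$. Taking $F = 1$ gives
\begin{equation}
\label{number}
\Sigma(Z) = n - \rho L + O(L^{-1}).
\end{equation}

We now return to $n = \lfloor \rho L \rfloor$. Then $p'$ is bounded, so adjacent slots are at distance comparable to $L^{-1}$. The roots of $\Phi_0$ are consecutive slots placed symmetrically about $0$. So $\Phi_0$ has only particles or only holes, and they occupy the slots nearest to $\pm \alpha$. By \eqref{number} and $Z \ge 1$, there are $O(1)$ of them, whence $\fe(\Phi_0) = O(L^{-1})$. As $\Omega$ minimizes $\sG_L$ on the $n$-particle space, we deduce that
\begin{equation}
\label{omegae}
\sH = \sG_L + L e_0 + O(L^{-1}); \qquad \omega = \fe + O(L^{-1}).
\end{equation}

\begin{lem}
\label{window}
Fix $R \ge 2$. For large $L$ and any unit vector $\Psi$, with $C$ independent of $R$,
\[
\sum_{x=1}^{R-1} \big\langle \Psi, (\hop_x + \hop_x^*) \Psi \big\rangle \ge R e_0 - C - \langle \Psi, \sH \Psi \rangle; \qquad \| \sN_x \Psi \| \le C \| (\sH + 1) \Psi \|.
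\]
\end{lem}

\begin{proof}
Detach the sites $1, \ldots, R$ and close the others into a ring. This changes $\sG_L$ by an operator of norm at most $6$. By \eqref{grand}, $\sG_{L-R} \ge -(L - R) e_0 - C$ for all particle numbers. With \eqref{omegae} and $\zeta > 0$, this gives the first bound. Detaching only the site $x$ gives $\sH = \zeta \sN_x + \sH' + O(1)$, where $\sH' \ge 0$ commutes with $\sN_x$. This gives the second.
\end{proof}

\subsection{The Spectrum Near the Ground State}
\label{Low}

\begin{proof}[Proof of Proposition \ref{freeenergy}]
By \eqref{omegae}, $\fe(\Omega) = O(L^{-1})$. So $\Omega$ has $O(1)$ particles and holes, all within $O(L^{-1})$ of $\pm \alpha$. Now apply \eqref{loglambda}.
\end{proof}

In the next proposition, the index $\ell$ counts the roots transferred from one end of $A$ to the other.

\begin{prop}
\label{spectrum}
There exist $c_0 > 0$, numbers $a_L \in [c, C]$, and an integer \emph{index} $\ell$ for each Bethe vector with $\omega \le c_0$, such that the following holds for every $\bw \in \{u,v\}^m$.
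\begin{enumerate}
\item Every Bethe vector satisfies $|\widehat{\Lambda}_{\bw}| \le \exp(-c m \omega + C m / L)$.
\item A vector of index $\ell$ has $\sum_j \theta_j = 2\pi n \ell / L + O(\omega + L^{-1})$ and $\mathfrak{j} = a_L \ell + O(\omega + L^{-1})$. Moreover, $|\mathfrak{j}| \ge c$ if $\ell \ne 0$.
\item For two vectors of the same index, with energies $\omega$ and $\omega'$, the values of $\widehat{\Lambda}_{\bw}$ differ by at most $C m (\omega + \omega' + L^{-1})$.
\item The index of $\Omega$ is $0$, and every other vector of index $0$ has $\omega \ge c / L$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to treat words with one letter, which we call $u$.

For (1), choose $c_u$ so that the even function $\widetilde{f} = \re f_u - c_u Z$ vanishes at $\pm \alpha$. We claim that $\widetilde{f}' < 0$ on $(0,\pi)$. Put $g = \re G_u$ and $Y = \widetilde{f} + g$. Then $Y = \cP(\one_{A^c} g + \one_A Y) - c_u$, and $Y = g$ at $\pm \alpha$. Hence $Y' = \cP(\one_{A^c} g' + \one_A Y')$. With $r = \min \{u, u^{-1}\}$, we have on $(0,\pi)$ that
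\[
0 < \cP g'(\theta) = \frac{\sin \theta}{qr + (qr)^{-1} - 2 \cos \theta} < \frac{\sin \theta}{r + r^{-1} - 2 \cos \theta} = g'(\theta).
\]
The first equality follows from the expansion $g' = \sum_{k \ge 1} r^k \sin k\theta$ when $r < 1$. When $r = 1$, we define $\cP g'$ by the kernel for odd functions and take a limit. Solve for $Y'$ by iteration, starting from $0$. The kernel for odd functions is nonnegative, so by induction each iterate is at most $\cP g'$ on $(0,\pi)$. Thus $\widetilde{f}' = Y' - g' < 0$, as claimed.

It follows that $\Sigma(\widetilde{f}) \le -c \fe$ for every Bethe vector, while $\Sigma(\widetilde{f}) = O(L^{-1})$ for $\Omega$. By \eqref{loglambda} and \eqref{number},
\[
\log |\Lambda_\Phi(u)| = L \mathfrak{f}(u) + c_u (n - \rho L) + \Sigma(\widetilde{f}) + O(L^{-1}).
\]
Together with \eqref{omegae}, this proves (1).

For the remaining parts, take $c_0$ so small that $\omega \le c_0$ forces every particle and hole to lie within $d = \frac12 \min \{ \alpha, \pi - \alpha \}$ of $\alpha$ or $-\alpha$. Let $d_\pm$ be the number of particles minus the number of holes near $\pm \alpha$, and set $N_\pm = \xi_\pm + d_\pm$. For any $f$ that is smooth away from $0$,
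\begin{equation}
\label{linear}
\Sigma(f) = N_+ f(\alpha) + N_- f(-\alpha) + O(\fe).
\end{equation}
The block of labels $\mathcal{B} = \{ I_- - d_-, \ldots, I_+ + d_+ \}$ has $n$ elements, so its midpoint is an integer. We define $\ell$ to be this midpoint.

Let $S_\pm$ be the sum of $|I - y_\pm|$ over the labels $I$ of the particles and holes near $\pm \alpha$. Let $S_\pm'$ be the same sum over the $|d_\pm|$ labels near $y_\pm$ at which $\mathcal{B}$ differs from $\{ I_-, \ldots, I_+ \}$. Then $D_\pm = S_\pm - S_\pm'$ is the total outward displacement of the labels $I_j$ from $\mathcal{B}$ at that end. It is a nonnegative integer, it is at most $C L \fe$, and $D_+ = D_- = 0$ only if $\{ I_j \} = \mathcal{B}$. Since $\phi$ is odd,
\[
\sum_j \theta_j = \frac{2\pi}{L} \sum_j I_j = \frac{2\pi}{L} (n \ell + D_+ - D_-) = \frac{2\pi n \ell}{L} + O(\fe).
\]

Choose a smooth odd periodic $F_1$, nonnegative on $[0,\pi]$, with $F_1(\theta) = \theta$ for $|\theta| \le \alpha + d$. By \eqref{odd}, $F_1^{\dr}(\alpha) > 0$. Applying \eqref{charge} and \eqref{linear} with $F = F_1$ and with $F = 1$, we find
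\begin{equation}
\label{npm}
N_\pm = \frac{n - \rho L}{2 Z(\alpha)} \pm \frac{\pi n \ell}{L F_1^{\dr}(\alpha)} + O(\omega + L^{-1}).
\end{equation}
Now take $F = 2(1-q) \sin$, for which $\sum_j F(\theta_j) = \mathfrak{j}$ and $F^{\dr}(\alpha) > 0$. This gives the formula for $\mathfrak{j}$, and decreasing $c_0$ gives the last claim in (2). Inserting \eqref{linear} and \eqref{npm} into \eqref{loglambda} gives (3), since $|\widehat{\Lambda}_{\bw}| \le 1$.

For (4), the index of $\Omega$ is $0$ by (2), since $\sJ \Omega = 0$. The vector $\Phi_0$ has index $0$, has $D_\pm = 0$, and has energy at most $C_1 / L$ for some $C_1 \ge 1$. Consider all Bethe vectors of index $0$ with $\omega \le C_1 / L$. Each has $O(1)$ particles and holes, with labels $y_\pm + O(1)$. By \eqref{charge} with $F(\theta) = P(\pm \alpha - \theta)$, each has $p'(\pm \alpha) = Z(\alpha) + O(L^{-1})$.

Put $\Upsilon = \varepsilon \circ \vartheta$ and $\gamma = 2\pi \varepsilon'(\alpha) / Z(\alpha) > 0$. Then $\Upsilon(y_\pm) = 0$ and $\Upsilon''' = O(L^{-3})$, and $\Upsilon' = \pm \gamma / L + O(L^{-2})$ within a bounded distance of $y_\pm$. The Euler--Maclaurin formula gives
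\[
\sum_j \Upsilon(I_j) = \sum_{I \in \mathcal{B}} \Upsilon(I) + \frac{\gamma (D_+ + D_-)}{L} + O(L^{-2}); \qquad \sum_{I \in \mathcal{B}} \Upsilon(I) = \int_{y_- - N_-}^{y_+ + N_+} \Upsilon - \frac{\gamma}{12 L} + O(L^{-2}).
\]
So, by \eqref{exact}, the eigenvalue of $\sG_L + L e_0$ is
\[
\sum_j \Upsilon(I_j) - \int_{y_-}^{y_+} \Upsilon = \frac{\gamma}{L} \Big( \frac{N_+^2 + N_-^2}{2} - \frac{1}{12} + D_+ + D_- \Big) + O(L^{-2}).
\]
By \eqref{npm}, the $N_\pm$ agree up to $O(L^{-1})$ for all the vectors under consideration. Only $\Phi_0$ among them has $D_+ + D_- = 0$. Hence $\Omega = \Phi_0$, and the others have $\omega \ge \gamma / 2L$.
\end{proof}

\subsection{Proof of Proposition \ref{crowded}}
\label{Crowded}

Suppose to the contrary that $\mathbb{P} [\max_x \lambda_x < K] \ge c$ along a subsequence. Set
\[
\psi(\lambda) = \max \big\{ 1 - L^{-2/3} \# \{ x : \lambda_x \ge K \}, 0 \big\}; \qquad \Psi = \frac{\psi \Omega}{\| \psi \Omega \|}.
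\]
Moving one particle changes $\psi$ by at most $L^{-2/3}$. Therefore
\[
\langle \psi \Omega, \sH \psi \Omega \rangle = \frac12 \sum_{\lambda, \lambda'} (\sT_1 + \sT_1^*)(\lambda', \lambda) \, \Omega(\lambda) \Omega(\lambda') \big( \psi(\lambda') - \psi(\lambda) \big)^2 \le L^{-1/3}.
\]
So $\langle \Psi, \sH \Psi \rangle = O(L^{-1/3})$, and the projection $\Psi'$ of $\Psi$ onto energies at most $L^{-1/6}$ satisfies $\| \Psi - \Psi' \| \to 0$. Also $\Psi$ is nonnegative and shift-invariant, and the event $\{ \lambda_x \ge K \}$ has $\Psi^2$-probability at most $L^{-1/3}$ for each $x$.

Fix $R$. Call a pattern of occupation numbers on $\{ 1, \ldots, R \}$ \emph{null} if the projection $\chi$ onto it satisfies $\| \chi \Psi \| \to 0$. For such a pattern, put $\mathsf{Y} = [\sH, \chi]$. The norms of $\mathsf{Y}$ and $[\sH, \mathsf{Y}]$ are bounded in $L$, and $\| \sH \Psi' \| \to 0$. Hence
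\[
\| \mathsf{Y} \Psi' \|^2 = \langle \mathsf{Y} \Psi', \sH \chi \Psi' \rangle + o(1) = \big\langle [\sH, \mathsf{Y}] \Psi', \chi \Psi' \big\rangle + o(1) = o(1).
\]
Thus $\chi \mathsf{Y} \Psi = \chi (\sT_1 + \sT_1^*) (1 - \chi) \Psi$ tends to $0$. All terms contributing to this vector are nonnegative, and the nonzero entries of $\hop_x$ are at least $1 - q$. So every pattern obtained from a null one by moving a particle across a bond within $\{ 1, \ldots, R \}$ is null.

Patterns with an entry at least $K$ are null, and hence so are all patterns with at least $K$ particles. Only finitely many patterns have all entries less than $K$. So, with $\Psi^2$-probability $1 - o(1)$, fewer than $K$ of the sites $1, \ldots, R$ are occupied. Since $|\langle \Psi, \hop_x \Psi \rangle| \le \| \one_{\lambda_x \ge 1} \Psi \|$, the Cauchy--Schwarz inequality gives
\[
\sum_{x=1}^{R-1} \big\langle \Psi, (\hop_x + \hop_x^*) \Psi \big\rangle \le 2 \sqrt{RK} + o(1).
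\]
For large $R$ this contradicts Lemma \ref{window}. \qed

\section{Fluctuation Estimates}
\label{Fluctuations}

In this section we prove Proposition \ref{fluctuations}. Section \ref{Currents} relates currents in the stack to diagonal operators, Section \ref{SumRules} estimates these operators on approximate ground states, and Section \ref{ProofFluctuations} completes the argument. We fix $\bw \in \{u,v\}^m$ and abbreviate $\widehat{\sT} = \widehat{\sT}_{\bw}$ and $\widehat{\Lambda} = \widehat{\Lambda}_{\bw}$. We also set $\sS = (1 - \re \widehat{\sT})^{1/2}$, which is diagonal in the Bethe basis and has norm at most $\sqrt{2}$.

\subsection{Currents and Height Operators}
\label{Currents}

Let $\cJ(x) = \sum_{i=1}^m \eta_i(x) \in [0,m]$ be the current across bond $x$ in the stack with word $\bw$. For a real function $g$ on the ring with sum zero, choose $G$ with $G(x+1) - G(x) = g(x)$, and set $\sX_g = \sum_x G(x) \sN_x$. If $g$ is supported in a fixed finite window, we choose $G$ supported there as well. Conservation of particles at each site gives
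\begin{equation}
\label{current}
\sX_g(\lambda^{(m)}) - \sX_g(\lambda^{(0)}) = \sum_x g(x) \cJ(x).
\end{equation}
From $[\sX_g, \hop_x] = g(x) \hop_x$, we obtain
\begin{equation}
\label{commutators}
\begin{gathered}
[\sH, \sX_g] = \sum_x g(x) (\hop_x - \hop_x^*); \qquad [\sJ, \sX_g] = i \sum_x g(x) (\hop_x + \hop_x^*); \\
\big[ \sX_g, [\sH, \sX_g] \big] = \sum_x g(x)^2 (\hop_x + \hop_x^*).
\end{gathered}
\end{equation}
Using $[\beta, \beta^*] = (1-q) q^{\sN}$, we also have
\[
[\sT_1^*, \hop_x] = (1-q) \big( q^{\sN_{x+1}} - q^{\sN_x} \big); \qquad [\sT_1, \hop_x] = (1-q) \big( \beta_x q^{\sN_{x+1}} \beta_{x+2}^* - \beta_{x-1} q^{\sN_x} \beta_{x+1}^* \big).
\]
Both are discrete gradients. Writing $\nabla g(x) = g(x+1) - g(x)$ and summing by parts, we see that each of $[\sH, [\sH, \sX_g]]$ and $[\sJ, [\sJ, \sX_g]]$ has the form
\begin{equation}
\label{gradient}
\sum_y \nabla g(y) \, \mathsf{d}_y, \qquad \text{with $\| \mathsf{d}_y \| \le C$ and $\mathsf{d}_y$ supported on $\{ y, y+1, y+2 \}$}.
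\end{equation}

\begin{lem}
\label{lln}
For any $R \ge 1$, we have
\[
\limsup_{L \to \infty} \, \E \bigg[ \Big( \frac{1}{R} \sum_{x=1}^R \cJ(x) - \tau_{\bw} \Big)^2 \bigg] \le \frac{Cm}{R}.
\]
\end{lem}

\begin{proof}
Let $\overline{\cJ} = L^{-1} \sum_x \cJ(x)$. For real $\xi$, we have $\E [e^{\xi L \overline{\cJ}}] = \prod_i \Lambda_\Omega(e^\xi w_i) / \Lambda_\Omega(w_i)$. By Proposition \ref{freeenergy} and the differentiability of $\mathfrak{f}$, the bounded variable $\overline{\cJ}$ converges to $\tau_{\bw}$ in probability.

Now let $g = R^{-1} \one_{[1,R]} - L^{-1}$. By \eqref{current},
\[
\E \bigg[ \Big( \frac{1}{R} \sum_{x=1}^R \cJ(x) - \overline{\cJ} \Big)^2 \bigg] = 2 \| \sS \sX_g \Omega \|^2.
\]
Every Bethe vector satisfies $1 - \re \widehat{\Lambda} \le C (m \omega + \mathfrak{j}^4)$. This is immediate if $\omega > c_0$. It follows from part (2) of Proposition \ref{spectrum} if $\ell \ne 0$, and from parts (3) and (4) if $\ell = 0$. Since $\sH \Omega = \sJ \Omega = 0$, we deduce from \eqref{commutators} and \eqref{gradient} that
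\[
\| \sS \sX_g \Omega \|^2 \le C m \big\langle \Omega, [\sX_g, [\sH, \sX_g]] \Omega \big\rangle + C \big\| [\sJ, [\sJ, \sX_g]] \big\|^2 \le C m \| g \|_2^2 + C \| \nabla g \|_1^2 \le \frac{Cm}{R}. \qedhere
\]
\end{proof}

\subsection{Sum Rules}
\label{SumRules}

Fix a sequence $\delta_L \to 0$. Call a vector \emph{soft} if it is a combination of Bethe vectors with $|\widehat{\Lambda} - 1| \le \delta_L$. By part (1) of Proposition \ref{spectrum}, these all have $\omega = o(1)$. Let $\Pi_\ell$ be the projection onto the Bethe vectors of index $\ell$, and let $\Pi = \sum_\ell \Pi_\ell$.

In this subsection, $g : \Z \to \mathbb{R}$ is a fixed function with finite support and sum zero, and $\widehat{g}(k) = \sum_x g(x) e^{ikx}$. Errors $o(1)$ may depend on $g$, $\bw$, $(\delta_L)$, and the test functions used, but they are uniform over soft unit vectors and over $\ell$. Constants $c$ and $C$ depend on none of these. By Lemma \ref{window}, \eqref{commutators}, and \eqref{gradient}, there is $C_g$ such that every soft $\Psi$ satisfies
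\begin{equation}
\label{apriori}
\| (\sH + 1)^2 \sX_g \Psi \| + \| \sX_g^2 \Psi \| \le C_g \| \Psi \|.
\end{equation}

\begin{lem}
\label{moments}
Let $\Psi = \Pi_\ell \Psi$ be a soft unit vector. For each Bethe vector $\Phi$, define $k \in (-\pi, \pi]$ by $k \equiv \sum_j \theta_j - 2\pi n \ell / L \pmod{2\pi}$. Let $\sigma$ be the measure giving $\Phi$ the mass $|\langle \Phi, \sX_g \Psi \rangle|^2$. For any continuous even $\chi \ge 0$ on $[-\pi, \pi]$,
\begin{gather}
\label{first}
c \int_{-\pi}^{\pi} \chi |\widehat{g}|^2 \, dk - o(1) \le \int \chi(k) \, \omega \, d\sigma \le C \int_{-\pi}^{\pi} \chi |\widehat{g}|^2 \, dk + o(1); \\
\label{third}
\int \chi(k) \, \omega^3 \, d\sigma \le C \int_{-\pi}^{\pi} \chi k^2 |\widehat{g}|^2 \, dk + o(1).
\end{gather}
\end{lem}

\begin{proof}
By part (2) of Proposition \ref{spectrum}, each of the vectors $\sH \Psi$, $(\sJ - a_L \ell) \Psi$, and $(\sU - e^{2\pi i n \ell / L}) \Psi$ has norm $o(1)$. We first treat $\chi = 1$.

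By \eqref{commutators} and \eqref{apriori},
\[
\int \omega \, d\sigma = \frac12 \sum_x g(x)^2 \big\langle \Psi, (\hop_x + \hop_x^*) \Psi \big\rangle + o(1).
\]
On any fixed window the expectations on the right agree up to $o(1)$, because $\Psi$ is an approximate eigenvector of $\sU$. Lemma \ref{window}, with a large constant $R$, then shows that they lie in $[e_0 / 2, 2]$. This gives \eqref{first}.

Next, put $\mathsf{Y} = [\sH, \sX_g] = -\mathsf{Y}^*$. Then
\[
\int \omega^3 \, d\sigma = \langle \mathsf{Y} \Psi, \sH \mathsf{Y} \Psi \rangle + o(1) = -\frac12 \sum_y \nabla g(y) \big\langle \Psi, [\mathsf{Y}, \mathsf{d}_y] \Psi \big\rangle + o(1),
\]
with $\mathsf{d}_y$ as in \eqref{gradient}. Since $\sum_x (\hop_x - \hop_x^*) = i \sJ$, we have
\[
[\mathsf{Y}, \mathsf{d}_y] = i g(y) [\sJ, \mathsf{d}_y] + \sum_{|x - y| \le 2} \big( g(x) - g(y) \big) [\hop_x - \hop_x^*, \mathsf{d}_y].
\]
The first term has expectation $o(1)$, because $\Psi$ is an approximate eigenvector of $\sJ$. Hence $\int \omega^3 \, d\sigma \le C \| \nabla g \|_2^2 + o(1)$, which gives \eqref{third}.

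Finally, let $f : \Z \to \mathbb{R}$ have finite support. Then $\sX_{f * g} = \sum_y f(y) \sU^y \sX_g \sU^{-y}$. So $\sX_{f*g} \Psi$ is obtained from $\sX_g \Psi$ by multiplying each Bethe coefficient by $\widehat{f}(k)$, up to an error. By \eqref{apriori}, that error is $o(1)$ even after applying $(\sH + 1)^2$. The case $\chi = 1$ for $f * g$ therefore gives the case $\chi = |\widehat{f}|^2$ for $g$. By the Fej\'er--Riesz theorem, this covers all nonnegative even trigonometric polynomials. The general case follows by uniform approximation.
\end{proof}

Set $\chi_m(k) = \min \{ m, |k|^{-1} \}$ and $\mathcal{I}(g) = \int_{-\pi}^{\pi} \chi_m |\widehat{g}|^2 \, dk$.

\begin{lem}
\label{soft}
If $\| g \|_1 \le 2$, then for large $L$ every soft unit vector $\Psi$ satisfies
\[
c \, \mathcal{I}(g) - C \le \| \sS \sX_g \Psi \|^2 \le C \, \mathcal{I}(g) + C.
\]
\end{lem}

\begin{proof}
Write $\sX = \sX_g$. We first show that transitions changing the index are negligible, in the sense that
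\begin{equation}
\label{diagonal}
\Big\| \sX \Psi - \sum_\ell \Pi_\ell \sX \Pi_\ell \Psi \Big\| \le C.
\end{equation}
By \eqref{commutators}, the operators $[\sH, \sX]$ and $[\sJ, \sX]$ have norm at most $4$. Using \eqref{apriori}, any soft unit vector $\Psi'$ satisfies $\| \sH \sX \Psi' \| \le 4 + o(1)$. In particular, $\| (1 - \Pi) \sX \Psi \| \le C$.

Let $\mathsf{I} = \sum_\ell \ell \, \Pi_\ell$. By part (2) of Proposition \ref{spectrum}, $a_L \mathsf{I} = \sJ \Pi - \mathsf{R}$, where $\mathsf{R}$ is diagonal in the Bethe basis with eigenvalues $O(\omega + L^{-1})$. Hence
\[
a_L [\mathsf{I}, \Pi \sX \Pi] \Psi' = \Pi [\sJ, \sX] \Psi' - \mathsf{R} \Pi \sX \Psi' + \Pi \sX \mathsf{R} \Psi'
\]
has norm at most $C$. Taking $\Psi' = e^{i \xi \mathsf{I}} \Psi$, we find that $\xi \mapsto e^{-i \xi \mathsf{I}} \Pi \sX \Pi e^{i \xi \mathsf{I}} \Psi$ is $C$-Lipschitz. Its value at $0$ is $\Pi \sX \Psi$, and its average over $[0, 2\pi]$ is $\sum_\ell \Pi_\ell \sX \Pi_\ell \Psi$. This proves \eqref{diagonal}.

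The vectors $\sS \Pi_\ell \sX \Pi_\ell \Psi$ are mutually orthogonal. By \eqref{diagonal}, it therefore suffices to prove the two bounds for $\| \sS \Pi_\ell \sX \Psi \|^2$ when $\Psi = \Pi_\ell \Psi$. We assume this and adopt the notation of Lemma \ref{moments}. The total mass of $\sigma$ is at most $C_g^2$.

For the upper bound, compare any Bethe vector of index $\ell$ with one that occurs in $\Psi$. Parts (2) and (3) of Proposition \ref{spectrum} give $|k| \le C \omega + o(1)$ and $|1 - \widehat{\Lambda}| \le C m \omega + o(1)$. Use the second estimate when $|k| \le m^{-1}$. Otherwise use the first, together with $|1 - \widehat{\Lambda}| \le 2$. In both cases, $1 - \re \widehat{\Lambda} \le C \chi_m(k) \omega + o(1)$. So \eqref{first} yields $\| \sS \Pi_\ell \sX \Psi \|^2 \le C \, \mathcal{I}(g) + o(1)$.

For the lower bound, put $y = \chi_m(k) \omega \le m \omega$. By part (1) of Proposition \ref{spectrum}, for any $\epsilon \in (0,1]$ and every Bethe vector,
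\[
1 - \re \widehat{\Lambda} \ge c \min \{ y, 1 \} - o(1) \ge c \epsilon^{1/2} (y - \epsilon y^3) - o(1).
\]
By \eqref{first}, $\int y \, d\sigma \ge c \, \mathcal{I}(g) - o(1)$. By \eqref{third} and $\chi_m^3 k^2 \le \chi_m$, we have $\int y^3 \, d\sigma \le C \, \mathcal{I}(g) + o(1)$. Choosing $\epsilon$ to be a small constant gives $\| \sS \sX \Psi \|^2 \ge c \, \mathcal{I}(g) - o(1)$. By \eqref{diagonal}, inserting $\Pi_\ell$ decreases the left side by at most $C$.
\end{proof}

\subsection{Proof of Proposition \ref{fluctuations}}
\label{ProofFluctuations}

Let $\Xi : \mathbb{R} \to [0,1]$ be Lipschitz, with $\mathfrak{m} = \E [\Xi(\overline{F})^2] > 0$. It suffices to show, with constants independent of $\Xi$, that
\begin{equation}
\label{goal}
(c \log m - C) \, \mathfrak{m} \le \E \big[ \Xi(\overline{F})^2 F_0 \big] \le (C \log m + C) \, \mathfrak{m}.
\end{equation}
Indeed, $\overline{F}$ is the conditional expectation of $F_0$ given the invariant $\sigma$-algebra. So we may replace $F_0$ by $\overline{F}$ in \eqref{goal}, and then take $\Xi$ supported above or below the claimed interval.

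We first represent the weight $\Xi(\overline{F})$ by a soft vector. On the ring of size $L$, consider the stationary stack with the two-sided periodic word $\cdots \bw \bw \bw \cdots$. Define $F_i$ from its seam as before, and let $\lambda^i$ be the configuration at the bottom of block $i$. Set
\[
\Xi^- = \Xi \bigg( \frac{1}{M} \sum_{i=-M}^{-1} F_i \bigg); \qquad \Xi^+ = \Xi \bigg( \frac{1}{M} \sum_{i=0}^{M-1} F_i \bigg).
\]
Let $M = M_L \to \infty$ so slowly that $(\Xi^-, \Xi^+, F_0)$ converges in law to $(\Xi(\overline{F}), \Xi(\overline{F}), F_0)$. This is possible by the ergodic theorem for the limiting sequence.

Put $\psi(\lambda^0) = \E [\Xi^- \,|\, \lambda^0] \in [0,1]$ and $\Psi = \psi \Omega$. By the Markov property, $\psi(\lambda^0)$ is also the conditional expectation of $\Xi^-$ given $(\lambda^0, \Xi^+)$. Hence
\[
\E \big[ (\Xi^- - \psi(\lambda^0))^2 \big] \le \E \big[ (\Xi^- - \Xi^+)^2 \big] \to 0.
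\]
Shifting by one block changes $\Xi^-$ by $O(M^{-1})$, so $\psi(\lambda^1) - \Xi^-$ also tends to $0$ in $L^2$. It follows that
\begin{equation}
\label{weights}
\| \Psi \|^2 \to \mathfrak{m}; \qquad \E \big[ \psi(\lambda^0) \psi(\lambda^1) F_0 \big] \to \E \big[ \Xi(\overline{F})^2 F_0 \big].
\end{equation}
Moreover, since $\widehat{\sT}$ is a contraction,
\[
\| \widehat{\sT} \Psi - \Psi \|^2 \le 2 \langle \Psi, (1 - \widehat{\sT}) \Psi \rangle = \E \big[ (\psi(\lambda^1) - \psi(\lambda^0))^2 \big] \to 0.
\]
So, for a suitable sequence $\delta_L \to 0$, there are soft vectors $\Psi'$ with $\| \Psi - \Psi' \| \to 0$.

Now fix $R$, and take $g = g_R = \one_{\{0\}} - R^{-1} \one_{[1,R]}$ and $\sX = \sX_g$. Let $\cJ$ denote the current in block $0$, so that $F_0 = (\cJ(0) - \tau_{\bw})^2$. By \eqref{current},
\[
\cJ(0) - \tau_{\bw} = \sX(\lambda^1) - \sX(\lambda^0) + \bigg( \frac{1}{R} \sum_{x=1}^R \cJ(x) - \tau_{\bw} \bigg).
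\]
Both $\cJ(0) - \tau_{\bw}$ and $\sX(\lambda^1) - \sX(\lambda^0)$ lie in $[-m, m]$. By Lemma \ref{lln}, up to an error of $C m^{3/2} R^{-1/2} + o(1)$, the second quantity in \eqref{weights} therefore equals
\[
\E \Big[ \psi(\lambda^0) \psi(\lambda^1) \big( \sX(\lambda^1) - \sX(\lambda^0) \big)^2 \Big] = \big\langle \Psi, [\sX, [\sX, \widehat{\sT}]] \Psi \big\rangle.
\]
The entries of $[\sX, [\sX, \widehat{\sT}]]$ lie between $0$ and those of $m^2 \widehat{\sT}$, so its norm is at most $m^2$. We may thus replace $\Psi$ by $\Psi'$ at a cost of $o(1)$. Expand the double commutator, and use \eqref{apriori} together with $\| \widehat{\sT} \Psi' - \Psi' \| + \| \widehat{\sT}^* \Psi' - \Psi' \| \to 0$. This gives
\[
\re \big\langle \Psi', [\sX, [\sX, \widehat{\sT}]] \Psi' \big\rangle = 2 \| \sS \sX \Psi' \|^2 + o(1).
\]
We apply Lemma \ref{soft} to $\Psi' / \| \Psi' \|$ and let $L \to \infty$, obtaining
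\[
\big( c \, \mathcal{I}(g_R) - C \big) \mathfrak{m} - C m^{3/2} R^{-1/2} \le \E \big[ \Xi(\overline{F})^2 F_0 \big] \le \big( C \, \mathcal{I}(g_R) + C \big) \mathfrak{m} + C m^{3/2} R^{-1/2}.
\]
As $R \to \infty$, the functions $\widehat{g}_R$ are bounded and tend to $1$ away from $k = 0$. Hence $\mathcal{I}(g_R)$ tends to $\int_{-\pi}^{\pi} \chi_m \, dk = 2 + 2 \log(\pi m)$. This proves \eqref{goal} and the proposition. \qed

\end{document}
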